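\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bar\eta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lr}{L^{\mathrm r}}
\newcommand{\Lex}{L^{\mathrm{ex}}}
\newcommand{\bxi}{\boldsymbol\xi}

\begin{document}

\title{A KPZ limit for NESS of a driven reaction model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the non-equilibrium stationary states (NESS) of the totally asymmetric exclusion process on $\Z$, perturbed by arbitrary positive local spin flips of rate $\eps$. We assume only that the reaction term has a single zero and that this zero is linearly stable. We prove that the relative entropy per site of the NESS with respect to a Bernoulli measure is $O(\eps^{2/3})$, and that at length scale $\eps^{-2/3}$ the density fluctuations converge to a universal limit. The limit is the value of a discounted last passage problem in the directed landscape with a Brownian potential. It is not Gaussian unless a fluctuation-dissipation identity holds.
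\end{abstract}

\maketitle

\section{Introduction}

A lattice gas whose local moves are not compatible with a common equilibrium relaxes to a non-equilibrium stationary state (NESS). Such a measure is almost never explicit, and a basic problem is to find how its density fluctuates at large scales.

When transport is diffusive, the expected answer is a Gaussian field with long-range correlations \cite{Spo}. For the reaction-diffusion models of \cite{DFL}, in which symmetric exclusion is perturbed by slow spin flips, such a central limit theorem was proved by Gon\c calves, Jara, Marinho and Menezes \cite{GJMM}, in dimensions $d\le3$ and for a weak quadratic reaction. Later work treats critical points, where the total mass is non-Gaussian \cite{DL,CLT}, and non-equilibrium fluctuations of other gradient systems \cite{LS}. All these results concern diffusive transport.

In one dimension, a gas driven by a field of order one is not diffusive: it belongs to the KPZ class. For the totally asymmetric simple exclusion process (TASEP) the scaling limit of the dynamics is known \cite{MQR,DOV,ACH}, while its ergodic stationary states are just Bernoulli measures. TASEP with weak creation and annihilation of particles is a standard model of driven transport \cite{PFF,Pop}; see \cite{XZ} for its hydrodynamics. If the flips do not preserve a product measure, neither the dynamics nor the stationary state is solvable, and we know of no earlier result on the fluctuations of the latter.

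In this article we determine these fluctuations. For flips of rate $\eps$, the NESS is indistinguishable from a product measure below the length $\eps^{-2/3}$. At that length it converges to the stationary state of a damped and randomly forced KPZ fixed point, an object that we construct along the way. The limit depends on the flip rates through a single parameter, and for all but one value of this parameter it is \emph{not} Gaussian. The central limit theorem for NESS thus fails generically for this class of driven systems, without any tuning to a critical point. We need no smallness, attractiveness or symmetry of the rates. In particular, the whole parameter range of the reaction in \cite{GJMM} is covered.

There are two main obstacles. First, the relative entropy method \cite{Yau,JM,GJMM} uses only the symmetric part of the dynamics, so it detects the length $\eps^{-1/2}$ and not $\eps^{-2/3}$. We use the fact that the main term in the entropy production is the particle current, and we estimate the current through the variational formula for TASEP. Second, the KPZ fixed point has no workable martingale problem, and the forcing created by the flips is too rough to be integrated pathwise along geodesics. We show that, on observables given by a maximum, the flips act on the NESS as a transport along a random vector field. This action is stable enough for a splitting argument.

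The exclusion process enters through two known results: the variance bound of Bal\'azs and Sepp\"al\"ainen \cite{BS} and the Airy sheet limit of Aggarwal, Corwin and Hegde \cite{ACH}. We also borrow the infinite-volume entropy argument of \cite{Hol}, the variational description of exclusion of \cite{Sep}, comparison with stationary processes as in \cite{Rez,CG}, and the use of shear invariance from the theory of the forced Burgers equation \cite{BCK}.

\subsection*{Outline} Section \ref{s2} contains the model and the results. The entropy estimate is proved in Section \ref{s3}. In Section \ref{s4} we identify the limit and show that it is not Gaussian. Section \ref{s5} discusses the results, and two auxiliary lemmas are proved in the Appendix.

\section{Model and statement of results}\label{s2}

Let $\Omega=\{0,1\}^{\Z}$ and let $\tau_x$ be the translations. We write $\nabla_{x,y}f$ for the change of $f$ when $\eta_x$ and $\eta_y$ are exchanged, and $\nabla_xf$ for its change when $\eta_x$ is flipped. Let $c^+$ and $c^-$ be strictly positive functions of $(\eta_x;\,0<|x|\le R)$, and set
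\[
c_0=c^+(1-\eta_0)+c^-\eta_0,\qquad c_x=\tau_xc_0,\qquad w=c_0(1-2\eta_0).
\]
We consider the Markov process with generator $L_\eps=\Lex+\eps\Lr$, where
\[
\Lex f=\sum_x\eta_x(1-\eta_{x+1})\nabla_{x,x+1}f,\qquad \Lr f=\sum_xc_x\nabla_xf .
\]
Let $\nu_p$ be the Bernoulli product measure of density $p$. The reaction term $F(p)=\nu_p(w)$ satisfies $F(0)>0>F(1)$. Our only assumption is
\begin{equation}\tag{H}
F\text{ has a single zero }\rho\text{ in }[0,1],\text{ and }\kappa:=-F'(\rho)>0.
\end{equation}
We put
\[
\chi=\rho(1-\rho),\qquad G=\nu_\rho(c_0),\qquad v=1-2\rho,\qquad n=\eps^{-2/3}.
\]
Throughout, $\mu=\mu_\eps$ is \emph{any} translation-invariant stationary measure of $L_\eps$. Such measures exist; for instance, limit points of the NESS on growing tori are of this kind. All estimates are uniform in the choice of $\mu$.

The rates of \cite{GJMM} are $c^+=a+\frac\lambda2(\eta_{-1}+\eta_1)$ and $c^-=b$. They satisfy (H) for all $a,b>0$ and $\lambda>-a$, and for them $G-2\kappa\chi=2\lambda\rho(1-\rho)^2$.

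\subsection*{Notation} Under $\P$ and $\E$ the configuration $\eta$ has law $\mu$, and all auxiliary randomness is independent of it unless stated otherwise. We write $\|\cdot\|_k$ for the norm of $L^k(\P)$. Let $\be_x=\eta_x-\rho$ and $\be_\Lambda=\prod_{x\in\Lambda}\be_x$. Every local function is a linear combination of these monomials. Constants $C,c$ never depend on $\eps$, which is always small.

The \emph{height function} is defined by $h(0)=0$ and $h(x)-h(x-1)=\be_x$. We build TASEP from independent rate one Poisson clocks: when the clock at $x$ rings,
\begin{equation}\label{rule}
h(x)\ \text{ is replaced by }\ \max\{h(x-1)-\rho,\ h(x+1)-1+\rho\}.
\end{equation}
This lowers $h(x)$ by one if $(\eta_x,\eta_{x+1})=(1,0)$, and does nothing otherwise.

\subsection{Hydrostatic limit}
Let $\mu^N$ and $\nu_\rho^N$ denote the marginals on $\{1,\dots,N\}$, and let $H(\cdot\,|\,\cdot)$ be the relative entropy.

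\begin{theorem}\label{t1}
For every $N$ and every local function $g$,
\[
H(\mu_\eps^N\,|\,\nu_\rho^N)\le CN\eps^{2/3},\qquad |\mu_\eps(g)-\nu_\rho(g)|\le C_g\,\eps^{2/3}.
\]
\end{theorem}

\subsection{Fluctuations of the NESS}
The fluctuation field is the derivative of
\[
\h^\eps(x)=n^{-1/2}h(nx),
\]
with $h$ interpolated linearly. Let $\cL^{\rm st}$ be the directed landscape of \cite{DOV}. We use the normalization
\[
\cL(y,s;x,t)=\sqrt{\chi/2}\;\cL^{\rm st}\big(y,\sqrt{8\chi}\,s;x,\sqrt{8\chi}\,t\big),\qquad \cL_t(y,x)=\cL(y,0;x,t).
\]
The KPZ fixed point is the evolution $f\mapsto\max_y\{f(y)+\cL_t(y,\cdot)\}$. We interrupt it at the times of a Poisson process of rate $1/\delta$ by the \emph{kicks}
\[
f\mapsto e^{-\kappa\delta}f+\sigma_\delta B,\qquad \sigma_\delta^2=\frac G{2\kappa}(1-e^{-2\kappa\delta}),
\]
where $B$ is a fresh standard two-sided Brownian motion. Call the resulting evolution $T_t^\delta$. If the kicks occur at $t_1<\dots<t_k$, and $t_0=0$, $t_{k+1}=t$, $y_{k+1}=x$, $B_0=0$, then
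\begin{equation}\label{lpp}
T^\delta_t0\,(x)=\max_{y_0,\dots,y_k}\sum_{j=0}^ke^{-\kappa\delta(k-j)}\big\{\cL(y_j,t_j;y_{j+1},t_{j+1})+\sigma_\delta B_j(y_j)\big\}.
\end{equation}
This is a last passage problem with discount rate $\kappa$ in a Brownian potential. Our main result is the following.

\begin{theorem}\label{t2}
Assume \textup{(H)}. As $\delta\to0$ and $t\to\infty$, the finite-dimensional distributions of $T_t^\delta0\,(\cdot)-T^\delta_t0\,(0)$ converge to those of a continuous process $\h$, whose law depends only on $(\chi,\kappa,G)$. Moreover,
\[
\h^\eps\longrightarrow\h\qquad\text{as }\eps\to0,
\]
in law for the topology of locally uniform convergence.
\end{theorem}

\begin{theorem}\label{t3}
The process $\h$ has centered stationary increments, and on bounded intervals its law is absolutely continuous with respect to that of $\sqrt\chi B$. If $G=2\kappa\chi$, then $\h$ has the law of $\sqrt\chi B$. If $G\ne2\kappa\chi$, then there is no interval on which the increments of $\h$ form a Gaussian process.
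\end{theorem}

Pinsker's inequality and the lower semicontinuity of total variation now give the exact range of local equilibrium.

\begin{corollary}\label{cor}
If $G\ne2\kappa\chi$, then $d_{\rm TV}(\mu_\eps^{N_\eps},\nu_\rho^{N_\eps})\to0$ if and only if $N_\eps\,\eps^{2/3}\to0$.
\end{corollary}

\section{The relative entropy method}\label{s3}

Let $\mathcal F_x=\sigma(\eta_y;\,y\le x)$ and define
\[
p_x=\E[\eta_x\,|\,\mathcal F_{x-1}],\qquad s_x=p_x-\rho,\qquad S_x=\E[\be_x\,|\,\eta_y,\ y\ne x].
\]
The variables $\eta_x-p_x$ are martingale differences, and $\|s_0\|_2\le\|S_0\|_2$. By the chain rule for entropy and Jensen's inequality,
\begin{equation}\label{chain}
H(\mu^N\,|\,\nu^N_\rho)\le N\,\E s_0^2/\chi .
\end{equation}
Let $\be^m$ be the average of $\be_x$ over a block of $m$ consecutive sites. Splitting $\be_x=(\eta_x-p_x)+s_x$ and using Azuma's inequality, we get
\begin{equation}\label{block}
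\|\be^m\|_2\le m^{-1/2}+\|s_0\|_2,\qquad \P(|\be^m|>\gamma)\le2e^{-\gamma^2m/8}+(2/\gamma)^k\,\E|s_0|^k\quad(k\ge1).
\end{equation}

\subsection{The entropy inequality}
For $\theta\in\R$ let
\[
\mathcal R(\eta,\theta)=(1-\eta_0)\Big\{c^+(\theta-1)+c^-\frac{\rho e^{\theta}}{1-\rho}\Big\}+\eta_0\Big\{c^+\frac{(1-\rho)e^{-\theta}}{\rho}-c^-(\theta+1)\Big\}.
\]
Then
\[
V:=\mathcal R(\cdot,0)=\big(c^+(1-\rho)-c^-\rho\big)\frac{\be_0}\chi,\qquad \partial_\theta\mathcal R(\cdot,0)=-\big(c^+(1-\rho)+c^-\rho\big)\frac{\be_0}\chi .
\]
As $F(\rho)=0$, we have $\nu_\rho(c^+)(1-\rho)=\nu_\rho(c^-)\rho=G/2$. Hence $V$ contains only monomials of degree at least two. Differentiating $F$ at $\rho$ shows that the coefficients of those of degree two add up to
\begin{equation}\label{alpha}
\alpha=\frac{G}{2\chi^2}-\frac\kappa\chi .
\end{equation}
The quantity to be estimated is the entropy production $\cE:=\E V$.

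\begin{lemma}\label{ent}
\textup{(a)} If $\theta(\eta)$ is bounded and does not depend on $\eta_0$, then $\E\mathcal R(\eta,\theta)\ge0$.

\textup{(b)} $\E S_0^2\le C\cE$.

\textup{(c)} If $\nabla_{x,x+1}g=0$, then $|\E[(\eta_x-\eta_{x+1})g]|\le C\sqrt{\eps\cE}\,\|g\|_2$.
\end{lemma}

\begin{proof}
We claim that for $\theta$ as in (a) and bounded $\psi$ with $\nabla_{0,1}\psi=0$,
\begin{equation}\label{var}
\eps\,\E\mathcal R(\eta,\theta)+\E\big[\eta_0(1-\eta_1)(\psi-1)+\eta_1(1-\eta_0)e^{-\psi}\big]\ge0 .
\end{equation}
By approximation we may take $\theta$ and $\psi$ local. Let $f=d\mu^N/d\nu_\rho^N$, which is positive because the flip rates are. Stationarity gives $\E L_\eps\log f=0$.

For a transition $\eta\to\eta'$ put $r=f(\eta')/f(\eta)$ and use $\log r\le re^{-\phi}-1+\phi$. Take $\phi=(1-2\eta_x)\tau_x\theta$ for the flip at $x$, and $\phi=\tau_x\psi$ for the jump from $x$. In the terms containing $r$, change variables from $\eta$ to $\eta'$. Each $x$ far from the boundary then contributes at most the left side of \eqref{var}. There are boundedly many other transitions, and each contributes at most $C\E r\le C$. Dividing by $N\to\infty$ proves \eqref{var}.

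The second term of \eqref{var} equals $\E[(\eta_0-\eta_1)\psi]+O(\E\psi^2)$. The choice $\psi=0$ gives (a). For (b), take $\theta=tS_0$ with $t>0$ small and expand $\mathcal R$ in $\theta$. For (c), take $\theta=0$ and $\psi=-tg_*$, where $g_*$ is the conditional expectation of $\eta_0-\eta_1$ given the events invariant under the exchange. This yields $\|g_*\|_2^2\le C\eps\cE$.
\end{proof}

Call a quantity \emph{negligible} if, for every $\gamma>0$, its absolute value is at most $\gamma\cE+C_\gamma/n$ for all small $\eps$. We write $\cN$ for any such quantity. For example, $\sqrt{\cE/n}$ is negligible. Our goal is to show that $\cE$ itself is negligible, which means that $\cE\le C/n$.

\subsection{Local equilibrium}

\begin{lemma}\label{oneblock}
For $k\ge1$, $\|s_k-s_0\|_2^2\le Ck\sqrt\eps\,\cE$. If $g$ is a local function of $(\eta_x;\,x\ge0)$, then
\[
\big\|\E[g\,|\,\mathcal F_{-1}]-\nu_{p_0}(g)\big\|_2\le C_g\,\eps^{1/4}\sqrt\cE .
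\]
\end{lemma}

\begin{proof}
By translation invariance, $\|s_k-s_0\|_2^2=2\E[s_0(\eta_0-\eta_k)]$. Apply Lemma \ref{ent}(c) to the $k$ bonds between $0$ and $k$. For the second claim let $g$ be a monomial. Under the conditional expectation, replace its last factor $\be_z$ by $s_z$, then $s_z$ by $s_0$, and iterate.
\end{proof}

The next lemma is the only place where we use that $F$ has no other zero.

\begin{lemma}\label{large}
$\E|s_0|^3$ is negligible.
\end{lemma}

\begin{proof}
Since $\E|s_0|^3\le\lambda\E s_0^2+\P(|s_0|>\lambda)$, it suffices to show that $\P(s_0>\lambda)$ is negligible for each fixed $\lambda\in(0,1-\rho)$. The lower tail is symmetric. Let $\gamma<\lambda/100$. By Chebyshev's inequality and the pigeonhole principle there is $\rho'$ such that
\begin{equation}\label{pigeon}
[\rho'-3\gamma,\rho'+3\gamma]\subset[\rho+\lambda/2,\rho+\lambda],\qquad \P(|p_0-\rho'|\le3\gamma)\le C_\lambda\gamma\,\cE .
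\end{equation}
Couple $\eta$ with a TASEP $\zeta$ that uses the same clocks and has no flips. By Ces\`aro averaging, the pair has a translation-invariant stationary law with marginals $\mu$ and $\nu_{\rho'}$. Let $g$ be the height of $\eta$ minus the height of $\zeta$. With $m=\lceil\log^2n\rceil$, define
\[
\mathcal V=\max\sum_i\big\{g(y_i')-g(y_i)-4m\big\},
\]
the maximum over all families $0\le y_1<y_1'\le y_2<y_2'\le\dots\le N$, possibly empty.

After a ring at $x\in(0,N)$, the value $g(x)$ lies between $g(x-1)$ and $g(x+1)$, by \eqref{rule}. Some optimal family therefore avoids $x$, and $\mathcal V$ has not increased. Rings at $0$ and $N$, and flips, change $\mathcal V$ by at most one. By stationarity,
\begin{equation}\label{kru}
\eps\sum_{x=1}^N\E[c_x\nabla_x\mathcal V]\ge-2 .
\end{equation}

Let $l=\lceil8m/\gamma\rceil$. Let $A_x$ be the event that, on every block of $m$ sites in $[x-l,x+l]$, the densities of $\eta$ and $\zeta$ are within $\gamma$ of $p_{x-R}$ and $\rho'$ respectively. By Azuma's inequality and Lemma \ref{oneblock},
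\[
\P(A_x^c)\le Cle^{-c\gamma^2m}+C\gamma^{-2}l^2\sqrt\eps\,\cE ,
\]
which is negligible. Suppose that $A_x$ holds and that the window $[x-l,x+l]$ lies in $[0,N]$. Say that a family covers $x$ if $y_i<x\le y_i'$ for some $i$.

If $p_{x-R}>\rho'+3\gamma$, then $g(y')-g(y)\ge\gamma(y'-y)-3m$ for $y<y'$ in the window, before and after a flip at $x$. Then every optimal family covers $x$. Indeed, a gap around $x$ between two intervals that lies inside the window can be filled with a gain, and a gap containing half of the window can receive a new interval with a gain. Hence $\nabla_x\mathcal V=1-2\eta_x$.

If $p_{x-R}<\rho'-3\gamma$, then $g(y')-g(y)\le-\gamma(y'-y)+3m$ in the window, and no optimal family covers $x$. Indeed, an interval inside the window can be dropped with a gain, and one containing half of the window can be split with a gain. Hence $\nabla_x\mathcal V=0$.

Dividing \eqref{kru} by $N\to\infty$ and using \eqref{pigeon}, we obtain
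\[
0\le\E\big[w\,\one\{p_{-R}>\rho'+3\gamma\}\big]+C_\lambda\gamma\,\cE+\cN .
\]
By Lemma \ref{oneblock} we may replace $w$ by $F(p_{-R})$, at a cost $C_\lambda\eps^{1/4}\cE$. By (H), $F\le-c_\lambda<0$ on $[\rho+\lambda/2,1]$. So $\P(s_0>\lambda)\le C_\lambda\gamma\cE+\cN$, and $\gamma$ is arbitrary.
\end{proof}

\begin{lemma}\label{mono}
If $|\Lambda|=2$, then $\E\be_\Lambda=\E[\be_0\be_1]+\cN$. If $|\Lambda|\ge3$, then $\E\be_\Lambda=\cN$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{ent}(c). For the second, let $\min\Lambda=-1$ and $m=\lceil n^{1/4}\rceil$. By Lemma \ref{ent}(c), replacing $\be_{-1}$ by the average $\be^m$ over $[-m,-1]$ costs $Cm\sqrt{\eps\cE}\le C\sqrt{\cE/n}$. By Lemma \ref{oneblock} and \eqref{block}, replacing the other factors by $s_0^{|\Lambda|-1}$ costs $C(n^{-1/8}+\sqrt\cE)\,n^{-3/8}\sqrt\cE$. Both costs are negligible. What remains is at most $\gamma\E s_0^2+\P(|\be^m|>\gamma)$. Conclude by \eqref{block} with $k=3$ and Lemma \ref{large}.
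\end{proof}

\subsection{The variational formula}\label{s33}
From now on $h_t$ is the height of TASEP \emph{without flips}, started from $\eta$. Its semigroup is $P_t$, and $\mathbf E$ is the expectation over the clocks.

A backward path from $(x,t)$ jumps to a neighboring site at each ring that it meets. It pays $\rho$ for a jump to the left and $1-\rho$ for a jump to the right. Let $-\ell_t(y,x)$ be the least cost of a path that ends at $(y,0)$, with $\ell_t=-\infty$ if there is none. Put $q=\lfloor vt\rfloor$ and $k_t(y,a)=\ell_t(y,a+q)+\chi t$. By \eqref{rule},
\[
h_t(a+q)+\chi t=\max_y\{h(y)+k_t(y,a)\}.
\]
Let $X^-(a)$ and $X^+(a)$ be the smallest and the largest maximizer. Paths cannot cross without meeting, so $X^\pm$ are nondecreasing in $a$. The displacement of all paths to either side is bounded by a Poisson variable of mean $t$.

A \emph{lattice profile} is a function $\xi$ on a finite set of integers in $[-D,D]$ with $\xi(b)\in\rho b+\Z$. Define
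\[
M_\xi(a)=\max_{y,b}\{h(y)+k_t(y,a+b)+\xi(b)\},
\]
and let $X_\xi^\pm(a)$ be the extreme maximizing values of $y$. They lie between $X^\pm(a-D)$ and $X^\pm(a+D)$. Set
\[
\Psi^\pm_\xi=\sum_a\big(\one\{X_\xi^\pm(a)\ge0\}-\one\{a\ge0\}\big),\qquad\Theta_\xi=\Psi^+_\xi-\Psi^-_\xi\ge0,\qquad \Phi_\xi=\Psi_\xi^+-\eta_0\Theta_\xi .
\]
For the trivial profile, which is $0$ on $\{0\}$, we write $\Psi_0^\pm$. Then $-\Psi_0^\pm=\min\{a:X^\pm(a)\ge0\}$, so by translation invariance and monotonicity
\begin{equation}\label{psi}
\Psi_0^\pm\text{ has the law of }X^\pm(0),\qquad |\Psi_\xi^\pm-\Psi_0^\pm|\le D .
\end{equation}

We use repeatedly the following \emph{mass transport} identity. Let $(g_x)$ be a bounded sequence, jointly stationary with $\eta$ and the clocks, and let $\mathsf g(x)-\mathsf g(x-1)=g_x$. Summing over translations gives
\begin{equation}\label{mt}
\E[g_0\Psi_\xi^\pm]=\E\big[\mathsf g(X_\xi^\pm(0))-\mathsf g(0)\big].
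\end{equation}
In particular, if $g_x=\phi_x-\phi_{x-1}$ with $\phi$ stationary, this expression is at most $2\|\phi\|_\infty$ in absolute value. Lemma \ref{dec} therefore shows that, for a stationary martingale difference sequence $(m_x)$ built from $\eta$ and any $N\ge1$,
\begin{equation}\label{mart}
|\E[m_0\Psi_\xi^\pm]|\le C\|m_0\|_{16}\big(N^{1/2}+N^{-1/2}\|\Psi^\pm_\xi\|_2\big).
\end{equation}
If $z=\max\Lambda$, then
\begin{equation}\label{split}
\be_\Lambda=\be_{\Lambda\setminus z}\,(\eta_z-p_z)+\be_{\Lambda\setminus z}\,s_z ,
\end{equation}
and the translates of the first term are martingale differences.

\begin{lemma}\label{flip}
Let $u=\mathbf E[M_\xi(0)-h(0)]$ and $K=\max_\pm\|\Psi_\xi^\pm\|_2$. Then
\begin{gather}
\E\Lr u=\E[w\Psi^+_\xi]+\E[c^-\eta_0\Theta_\xi],\qquad (1-\rho)\E[\eta_0\Theta_\xi]=\E[\be_0\Psi_\xi^+]-\E[S_0\Phi_\xi],\label{flip1}\\
|\E\Lr u|+\E[\eta_0\Theta_\xi]\le C\big\{\sqrt n+(n^{-1/2}+\sqrt\cE)K\big\}.\label{flip2}
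\end{gather}
\end{lemma}

\begin{proof}
Up to a constant, a flip at $x$ adds $(1-2\eta_x)\one_{[x,\infty)}$ to $h$. The finite values that compete in $M_\xi(a)$ differ by integers. So $M_\xi(a)$ changes by $\one\{X^+_\xi(a)\ge x\}$ if $\eta_x=0$, and by $-\one\{X_\xi^-(a)\ge x\}$ if $\eta_x=1$. Summing over translations gives $\E\Lr u=\E[w\Phi_\xi]$, which is the first identity.

The same description shows that $\Phi_\xi$ is a sum of differences between the values at $\eta_0=1$ and $\eta_0=0$. It therefore does not depend on $\eta_0$, and $\E[\be_0\Phi_\xi]=\E[S_0\Phi_\xi]$. This is the second identity.

Finally, $w$ has no constant term. Thus \eqref{flip2} follows from \eqref{flip1}, \eqref{split}, \eqref{mart} with $N=n$, and Lemma \ref{ent}(b).
\end{proof}

The functions $u$ above have summable oscillations, by the Poisson bound on paths. They are thus in the domain of the generators \cite[Chapter I]{Lig}, and stationarity reads $\E\Lex u=-\eps\E\Lr u$.

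\subsection{The main lemma}

\begin{lemma}[Main lemma]\label{main}
For all $t\ge0$,
\begin{equation}\label{Xbound}
\|X^\pm(0)\|_2\le C\big(1+t^{2/3}+t\sqrt\cE\big).
\end{equation}
Moreover, $-|\cN|\le\E[\be_0\be_1]\le\E s_0^2+\cN$.
\end{lemma}

\begin{proof}
The bound \eqref{Xbound} is clear for $t\le1$, so let $t\ge1$. Let $X$ be $X^+(0)$ or $X^-(0)$, let $K=\|X\|_2$, and let $U_t=\E[h(X)+k_t(X,0)]$. We estimate $\E h(X)$ by \eqref{psi}, \eqref{mt} and \eqref{mart} with $N=t^{2/3}$, and $\E k_t(X,0)$ by Lemma \ref{shape}. For $\gamma\in(0,\frac12]$ this gives
\begin{equation}\label{upper}
U_t\le C_\gamma t^{1/3}+\big(\|s_0\|_2+Ct^{-1/3}\big)K-(1-\gamma)\frac{K^2}{4t}.
\end{equation}

This bound uses only translation invariance, so it also holds for an independent height $h^\nu$ of law $\nu_\rho$. In that case $U_t=0$ and $s_0=0$. Its maximizer therefore satisfies $\|X^\nu\|_2\le Ct^{2/3}$, and then $\E k_t(X^\nu,0)=-\E h^\nu(X^\nu)\ge-Ct^{1/3}$ by \eqref{mart}. The point $X^\nu$ is independent of $h$, and $|\E\be_0|\le C\sqrt\cE$. Using $X^\nu$ as a competitor for $h$ we get
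\begin{equation}\label{lower}
U_t\ge-Ct^{1/3}-Ct^{2/3}\sqrt\cE .
\end{equation}
Together, \eqref{upper} and \eqref{lower} imply \eqref{Xbound}. Maximizing \eqref{upper} over $K$ gives
\begin{equation}\label{upper2}
U_t\le(1+4\gamma)\,t\,\E s_0^2+C_\gamma t^{1/3}.
\end{equation}

We now use stationarity. Let $j=\eta_0(1-\eta_1)$ and $u_t=\mathbf E[h_t(0)-h(0)]=-\int_0^tP_rj\,dr$. Then $\Lex u_t=j-P_tj$, so $\E P_tj=\E j+\eps\E\Lr u_t$. Also $\E j=\chi+v\E\be_0-\E[\be_0\be_1]$ and $U_T=\E u_T+\chi T+\lfloor vT\rfloor\E\be_0$. Therefore
\[
U_T=T\,\E[\be_0\be_1]-\eps\int_0^T\E\Lr u_t\,dt+O(1).
\]
Stationarity of the density gives $\E w=0$. Hence moving the endpoint in $u_t$ from $0$ to $q$ does not change $\E\Lr u_t$, and \eqref{flip2} applies. Take $T=\gamma n^{3/2}=\gamma/\eps$. By \eqref{flip2} and \eqref{Xbound},
\[
\big|\E[\be_0\be_1]-U_T/T\big|\le C\gamma\,\cE+C\sqrt{\cE/n}+C_\gamma/n .
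\]
As $T^{-2/3}=C_\gamma/n$ and $\gamma$ is arbitrary, \eqref{lower} and \eqref{upper2} complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
By Lemmas \ref{mono} and \ref{main},
\[
\cE=\alpha\,\E[\be_0\be_1]+\cN\le\alpha_+\,\E s_0^2+\cN,\qquad\alpha_+=\max\{\alpha,0\}.
\]
Next apply Lemma \ref{ent}(a) with $\theta=s_{-R}/\chi$, and expand $\mathcal R$ to second order in $\theta$. Under $\nu_p$, the means of $\partial_\theta\mathcal R(\cdot,0)$ and $\partial^2_\theta\mathcal R(\cdot,0)$ are $-G(p-\rho)/\chi+O((p-\rho)^2)$ and $G+O(|p-\rho|)$. Lemmas \ref{oneblock} and \ref{large} then give
\[
0\le\cE-\frac G{2\chi^2}\,\E s_0^2+\cN .
\]
Since $\kappa>0$, \eqref{alpha} shows that $\alpha_+<G/2\chi^2$. It follows that $\E s_0^2$ is negligible, and so is $\cE$. We have proved that
\begin{equation}\label{final}
\E s_0^2\le\E S_0^2\le C\cE\le C/n .
\end{equation}
The entropy bound follows from \eqref{chain}. By Lemmas \ref{mono} and \ref{main}, monomials of degree at least two have mean $O(1/n)$. Finally $0=\E w=-\kappa\E\be_0+O(1/n)$, which takes care of degree one. \qed

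\section{Density fluctuations}\label{s4}

We use the following known facts.

\begin{proposition}[\cite{DOV,MQR,ACH}]\label{known}
\textup{(a)} The process $\cL_t(y,x)+(x-y)^2/4t$ is continuous, and its law is invariant under shifts of either variable. For $y\le y'$ and $x\le x'$,
\[
\cL_t(y,x)+\cL_t(y',x')\ge\cL_t(y',x)+\cL_t(y,x').
\]

\textup{(b)} $|\cL_t(y,x)+(x-y)^2/4t|\le Z\,t^{1/3}\log^2\big(2+t^{-2/3}(|x|+|y|)\big)$, where all moments of $Z$ are bounded uniformly in $t$.

\textup{(c)} The KPZ fixed point preserves the law of the increments of $\sqrt\chi B$.

\textup{(d)} Let $\hat\ell_t(y,\cdot)$ be the TASEP height at time $t$ when initially exactly the sites up to $y$ are occupied and the height at $y$ is zero. The same clocks are used for all $y$. Put $\hat k_t(y,a)=\hat\ell_t(y,a+q)+\chi t$. For fixed $s>0$,
\[
n^{-1/2}\,\hat k_{sn^{3/2}}(ny,nx)\longrightarrow\cL_s(y,x)
\]
in law, locally uniformly in $(y,x)$.
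\end{proposition}

Parts (a) and (b) are in \cite[Sections 9 and 10]{DOV}, and (c) is in \cite{MQR}. Part (d) is the Airy sheet theorem of \cite{ACH}, for TASEP and velocity $v$.

By monotonicity of \eqref{rule}, $k_t(y,a)\le\hat k_t(y,a)\le h_t(a+q)+\chi t-h(y)$. So the maximizers of Section \ref{s33} are still maximizers, with the same value, when $k_t$ is replaced by $\hat k_t$.

\subsection{Tightness}
Let $\mathfrak m^\eps$ and $\mathfrak S^\eps$ be defined like $\h^\eps$, with $\eta_x-p_x$ and $S_x$ in place of $\be_x$. By \eqref{final} and the martingale central limit theorem, $\mathfrak m^\eps$ converges to a Brownian motion of variance $\chi$. The derivatives of $\h^\eps-\mathfrak m^\eps$ and $\mathfrak S^\eps$ are bounded in $L^2(\P)$. So the triple is tight.

Fix a subsequential limit $(\h,\mathfrak m,\mathfrak S)$. It has jointly stationary increments, and $\E\h(x)=0$ by Theorem \ref{t1}. Lower semicontinuity of entropy gives
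\begin{equation}\label{ac}
H\big(\text{law of }\h\text{ on }[-l,l]\ \big|\ \text{law of }\sqrt\chi B\text{ on }[-l,l]\big)\le Cl .
\end{equation}
Define
\[
W=\frac G{2\chi}(\h-\mathfrak S)-\kappa\h ,
\]
and define $W^\eps$ in the same way. By Lemma \ref{dec}, for every $\beta\in(0,1]$ each of $\h$ and $W$ can be written as
\begin{equation}\label{reg}
\phi(x)-\phi(0)+\int_0^xb,\qquad|\phi|\le\beta,\qquad\|b(0)\|_2\le C/\beta ,
\end{equation}
with $\phi$ and $b$ jointly stationary with all increments. By the maximal ergodic theorem, $|\h(y)|+|W(y)|\le\mathsf H\,(1+|y|)$ for some $\mathsf H\in L^2$.

Let $f$ be a smooth function with bounded derivatives of the variables $z_i=\h(x_i)$, $i=1,\dots,k$. Then
\begin{equation}\label{stein}
\E\sum_iW(x_i)\,\partial_if=\E\Big[\frac G2\sum_{i,j}\mathrm{Cov}(B(x_i),B(x_j))\,\partial_{ij}f-\kappa\sum_iz_i\partial_if\Big].
\end{equation}
To see this, start from
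\[
\E[(\be_x-S_x)g]=\E\big[(\rho+S_x)(1-\rho-S_x)\,(g|_{\eta_x=1}-g|_{\eta_x=0})\big].
\]
Take $g=\partial_if$ evaluated at $\h^\eps$, sum over $x$ between $0$ and $nx_i$, and pass to the limit using Taylor's formula and \eqref{final}. The operator on the right of \eqref{stein} generates the Ornstein--Uhlenbeck flow $\h\mapsto e^{-\kappa t}\h+\sigma_tB$. So this flow acts on the law of $\h$ as transport along $W$.

\subsection{The Boltzmann--Gibbs principle}
We now show that the flips act in the same way, even on observables that have been evolved by TASEP.

\begin{lemma}\label{bg}
Let $\xi,\xi'$ be lattice profiles with $D=O(n)$, let $t=O(n^{3/2})$, and let $u=\mathbf E[M_\xi(0)-M_{\xi'}(0)]$. Uniformly in these data,
\[
n^{-1/2}\,\E\Lr u=\E\big[W^\eps(X^+_\xi(0)/n)-W^\eps(X^+_{\xi'}(0)/n)\big]+o(1).
\]
\end{lemma}

\begin{proof}
Let $\Psi^\pm$, $\Theta$ and $\Phi$ be the differences of the corresponding quantities for $\xi$ and $\xi'$. By \eqref{psi}, \eqref{flip2}, \eqref{Xbound} and \eqref{final},
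\[
|\Psi^\pm|\le Cn,\qquad\E[\eta_0|\Theta|]\le C\sqrt n .
\]
We first claim that, if $|g|\le1$ and $\nabla_{y,y+1}g=0$, then
\begin{equation}\label{swap}
|\E[(\eta_y-\eta_{y+1})g\Psi^\pm]|\le C .
\end{equation}
Let $\Psi^\flat$ be $\Psi^\pm$ evaluated after an attempted jump from $y$ to $y+1$. It is invariant under the exchange of $\eta_y$ and $\eta_{y+1}$. By Lemma \ref{ent}(c), its contribution to \eqref{swap} is at most $Cn\sqrt{\eps/n}\le C$. The jump only lowers $h(y)$, so it can change $X_\xi^\pm(a)$ only if $X^\pm_\xi(a)=y$. The expected number of such $a$ is one. Hence $\E|\Psi^\pm-\Psi^\flat|\le2$, proving \eqref{swap}.

Let $m=\lceil n^{1/4}\rceil$. By \eqref{swap}, in a product of occupation variables tested against $\Psi^\pm$, an extreme factor $\be_x$ can be replaced by an average $\be^m$ over the adjacent outer block. The cost is $O(m)=o(\sqrt n)$. Note that $\|\be^m\|_{16}\to0$ by \eqref{block}.

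Consider $\E[w\Psi^+]$. By \eqref{swap}, the monomials of degree one contribute $-\kappa\E[\be_0\Psi^+]+O(1)$. In a monomial of higher degree, replace the leftmost factor by $\be^m$ and split the rightmost one as in \eqref{split}. The martingale part contributes $o(\sqrt n)$ by \eqref{mart} with $N=n$. The other part contributes at most $Cn\|\be^m\|_2\|s_0\|_2=o(\sqrt n)$.

Consider next $\E[c^-\eta_0\Theta]$. Each non-constant monomial of $c^-$ has a factor that is extreme even after $\eta_0$ is included. Replacing it by $\be^m$ leaves at most
\[
\E[|\be^m|\,\eta_0|\Theta|]\le C\gamma\sqrt n+Cn\,\P(|\be^m|>\gamma).
\]
This is $o(\sqrt n)$, by \eqref{block} with $k=2$ and because $\gamma$ is arbitrary. The constant term of $c^-$ is $G/2\rho$. So \eqref{flip1} gives
\[
\E\Lr u=-\kappa\E[\be_0\Psi^+]+\frac G{2\chi}\big(\E[\be_0\Psi^+]-\E[S_0\Phi]\big)+o(\sqrt n).
\]
Finally, $\E|S_0(\Phi-\Psi^+)|\le\|S_0\|_2\|\eta_0\Theta\|_2\le Cn^{1/4}$. The lemma follows from \eqref{mt}.
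\end{proof}

\subsection{Two identities}
For $\xi:\R\to[-\infty,\infty)$ let $M(f,\xi)=\max(f+\xi)$, and let $X(f,\xi)$ be the largest maximizer. A random pair $\bxi=(\xi,\xi')$, independent of $(\h,W)$, is \emph{admissible} if the following hold.
\begin{itemize}
\item Either both functions are continuous, or both are finite exactly on the same fixed finite set, which contains $0$.
\item The difference $\xi-\xi'$ is bounded by a constant on the set where they are finite.
\item $\xi(y)\le Z-cy^2$ and $\xi(0)\ge-Z$, where $c>0$ and $Z$ has all moments.
\end{itemize}
Comparing with $y=0$ shows that $|X(\h,\xi)|\le C(1+\mathsf H+Z)$. Hence $W(X(\h,\xi))$ is dominated by an integrable variable. The maximizer is almost surely unique, by \eqref{ac} and \cite[Lemma 2.6]{KP}. Define
\[
\Lambda(\bxi)=\E[M(\h,\xi)-M(\h,\xi')],\qquad\Gamma(\bxi)=\E\big[W(X(\h,\xi))-W(X(\h,\xi'))\big].
\]
The duals of the two steps in $T^\delta$ are
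\[
\mathsf A_t\xi(y)=\max_x\{\cL_t(y,x)+\xi(x)\},\qquad\mathsf O_t\xi=e^{\kappa t}(\xi+\sigma_tB).
\]
They act on both members of a pair with the same fresh randomness. By Proposition \ref{known}(b) they preserve admissibility, with bounds that are uniform for bounded $t$.

\begin{proposition}\label{ident}
For every admissible $\bxi$ and $t>0$,
\begin{align}
\Lambda(\mathsf A_t\bxi)-\Lambda(\bxi)&=-\int_0^t\Gamma(\mathsf A_s\bxi)\,ds,\label{id1}\\
e^{-\kappa t}\Lambda(\mathsf O_t\bxi)-\Lambda(\bxi)&=\int_0^te^{-\kappa s}\,\Gamma(\mathsf O_s\bxi)\,ds.\label{id2}
\end{align}
\end{proposition}

\begin{proof}
It suffices to treat deterministic pairs with finite support. The general case follows by conditioning and restricting to finer and larger finite grids, using uniqueness of the maximizers and dominated convergence.

For \eqref{id2}, apply \eqref{stein} to the average over $B$ of
\[
M(e^{-\kappa s}\h+\sigma_sB,\xi)-M(e^{-\kappa s}\h+\sigma_sB,\xi').
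\]
This function is smooth for $s>0$ and solves the backward equation of the Ornstein--Uhlenbeck flow. Integrating in $s$ gives \eqref{id2}.

For \eqref{id1}, approximate $\sqrt n\,\xi(\cdot/n)$ and $\sqrt n\,\xi'(\cdot/n)$ by lattice profiles with a common support in $[-D,D]$, where $D=O(n)$. Let $u_r$ be the function of Lemma \ref{bg} at time $r$. Up to a translation, $u_r=P_ru_0$. Stationarity therefore gives
\[
\E u_{tn^{3/2}}-\E u_0=-\int_0^t\E\Lr u_{sn^{3/2}}\,ds .
\]
We divide by $\sqrt n$ and let $\eps\to0$. The rescaled maximizers are bounded in $L^2$ by \eqref{Xbound} and \eqref{final}. By Proposition \ref{known}(d) and uniqueness of the limiting maximizers, they converge in law, jointly with $W^\eps$ and the maximal values. The left side is the mean of a bounded variable, so it tends to the left side of \eqref{id1}.

On the right side we use Lemma \ref{bg}, and it remains to check uniform integrability. By Lemma \ref{dec} with $N=n$, the increments of $W^\eps(\cdot/n)$ have the form $\phi_x-\phi_{x-1}+b_x$ with $|\phi|\le C$ and $\|b_0\|_2\le C/n$. Let $J=(X^+(-D),X^+(D)]$. For any $\lambda>0$, the variable in Lemma \ref{bg} is bounded by
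\[
C+\sum_{x\in J}|b_x|\le C+\lambda\frac{|J|}n+\frac n\lambda\sum_{x\in J}b_x^2 .
\]
Here $|J|/n$ is bounded in $L^2$. By mass transport, the last term has mean $2Dn\,\E b_0^2/\lambda\le C/\lambda$. This proves uniform integrability, and also a bound uniform in $s$. So the right side converges as well.
\end{proof}

\subsection{Stability estimates}
Fix points $0=x_0,x_1,\dots,x_k$ in $[-D,D]$ and real numbers $a_i$. Let $\mathfrak g_i$ be independent standard Gumbel variables. We take the pair $\bxi=(\xi,\xi')$ given by $\xi(x_i)=a_i+\mathfrak g_i$ and $\xi'(x_i)=\mathfrak g_i$. The average of $M(f,\xi)-M(f,\xi')$ over the Gumbel variables is
\[
\varphi_a(f)=\log\sum_ie^{f(x_i)+a_i}-\log\sum_ie^{f(x_i)} .
\]
In this subsection the kick times are fixed. We write $T=T_t^\delta$, and $\omega=e^{-\kappa\delta\cdot\#\{\text{kicks}\}}$. Let $\bxi_t$ be obtained from $\bxi$ by applying the operators $\mathsf A$ and $\mathsf O_\delta$ in reverse order, so that
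\[
M(Tf,\xi)=\omega M(f,\xi_t).
\]
Call a continuous random function $f$ \emph{tame} if it is independent of $T$ and $\mathfrak g$, has stationary increments, vanishes at $0$, and satisfies $\sup_y|f(y)|/(1+|y|)\in L^2$. Its mean slope is $\bar f=\E f(1)$. Then $Tf$ has stationary increments and mean slope $\omega\bar f$. Indeed, $Tf-\omega f$ is a combination of the kicks' Brownian motions plus an integrable stationary process.

\begin{lemma}\label{stab}
Let $f$ and $f'=f+\phi-\phi(0)+\int_0^\cdot b$ be tame. Assume that $\phi$ and $b$ are jointly stationary with the increments of $f$, that $|\phi|\le\beta$, and that $\|b(0)\|_2\le\beta'$. Then
\begin{gather}
\E\big|(Tf'-Tf)(x)-(Tf'-Tf)(0)\big|\le\omega(2\beta+\beta'|x|),\label{st1}\\
\E|X(f',\xi_t)-X(f,\xi_t)|\le C(1+t)(\beta'+\sqrt\beta).\label{st2}
\end{gather}
The constant does not depend on $\delta$ or on the kick times.
\end{lemma}

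\begin{proof}
The map $T$ contracts uniform distances by the factor $\omega$. By the inequality in Proposition \ref{known}(a), if $f'-f$ is nondecreasing then so is $Tf'-Tf$. Splitting $b$ into its positive and negative parts gives \eqref{st1}.

Let $\iota(x)=x$. By Proposition \ref{known}(a), one step of the KPZ fixed point of length $s$ satisfies
\[
\max_y\{f(y)+py+\cL_s(y,x)\}\overset{d}=\max_y\{f(y)+\cL_s(y,x+2sp)\}+px+sp^2
\]
as processes in $x$. A shift of $B$ changes its law only by a centered additive constant. By induction on the steps,
\[
T(f+p\iota)\overset d=Tf(\cdot+2\tau p)+\omega p\,\iota+C_p ,
\]
where $\tau\in[0,t]$ depends only on $t$, $\delta$ and the kick times, and $\E C_p=cp^2$. Consequently,
\[
\omega\,\E M(f+p\iota,\xi_t)=\E\log\sum_ie^{Tf(x_i)+\omega px_i+a_i}+2\tau\omega\bar f\,p+cp^2+c'.
\]
The right side is differentiable at $p=0$. The one-sided derivatives of the left side are $\omega$ times the means of the extreme maximizers. So the maximizer is almost surely unique, and
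\begin{equation}\label{mean}
\E X(f,\xi_t)=2\tau\bar f+\E\,\frac{\sum_ix_ie^{Tf(x_i)+a_i}}{\sum_ie^{Tf(x_i)+a_i}} .
\end{equation}

Let $f^\pm=f\pm\int_0^\cdot(|b|+\sqrt\beta)$. Denote by $X,X',X_\pm$ the maximizers for $f,f',f^\pm$. Then $X_-\le X\le X_+$. Adding the two inequalities that express the optimality of $X'$ and $X_+$ gives $(f^+-f')(X')\le(f^+-f')(X_+)$. Hence $\sqrt\beta\,(X'-X_+)\le2\beta$, and similarly for $X_-$. Therefore
\[
|X'-X|\le X_+-X_-+2\sqrt\beta .
\]
By \eqref{mean} and \eqref{st1}, $\E[X_+-X_-]\le C(1+t)(\beta'+\sqrt\beta)$.
\end{proof}

\begin{lemma}\label{gamma}
For $0\le s\le\delta\le1$ we have $|\Gamma(\mathsf O_s\bxi_t)|\le C$ and
\[
|\Gamma(\mathsf O_s\bxi_t)-\Gamma(\bxi_t)|\le C(1+t)\,\delta^{1/12}.
\]
\end{lemma}

\begin{proof}
We have $X(\h,\mathsf O_s\xi_t)=X(f_s,\xi_t)$, where $f_s=e^{-\kappa s}\h+\sigma_sB$. Decompose $\h$ by \eqref{reg} with $\beta=1$, and $B$ by Lemma \ref{dec} with $\beta=\delta^{1/6}$. Then $f=\h$ and $f'=f_s$ satisfy the hypotheses of Lemma \ref{stab} with $\beta=C\delta^{2/3}$ and $\beta'=C\delta^{1/3}$. So the maximizers move by at most $C(1+t)\delta^{1/3}$ in mean.

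Let $Y_s(z)$ and $Y'_s(z)$ be the maximizers for $f_s$ when the terminal profiles $\xi$ and $\xi'$ are translated by $z$. Put
\[
\Psi_s=\int\big(\one\{Y_s(z)>0\}-\one\{Y'_s(z)>0\}\big)\,dz .
\]
The largest maximizer for a single endpoint is nondecreasing in that endpoint, so $|\Psi_s|\le2D$. Mass transport gives $\E|\Psi_s-\Psi_0|\le C(1+t)\delta^{1/3}$. If $W$ is decomposed as in \eqref{reg}, mass transport also gives
\[
|\Gamma(\mathsf O_s\bxi_t)-\E[b(0)\Psi_s]|\le2\beta .
\]
The choice $\beta=1$ proves the first bound. The difference in the second bound is at most $4\beta+C\beta^{-1}(1+t)^{1/2}\delta^{1/6}$, and we take $\beta=\delta^{1/12}$.
\end{proof}

\subsection{Convergence}
We prove Theorem \ref{t2}. Let $\delta\le\min\{1,1/\kappa\}$. A Poisson process is invariant under time reversal. So we may generate $(\bxi_t,\omega_t)_{t\ge0}$ by running $\mathsf A$ and applying $\mathsf O_\delta$ at Poisson times. Let $\mathsf E$ be the expectation over these times. Then $\mathsf E\omega_t\le e^{-\kappa t/2}$ and
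\[
\E\varphi_a(T_t^\delta\h)=\mathsf E[\omega_t\Lambda(\bxi_t)].
\]
Apply \eqref{id1} between kicks and \eqref{id2} at each kick, and compensate the Poisson process. This gives
\[
\E\varphi_a(T_t^\delta\h)-\E\varphi_a(\h)=\int_0^t\mathsf E\Big[\omega_r\Big(\frac1\delta\int_0^\delta e^{-\kappa s}\,\Gamma(\mathsf O_s\bxi_r)\,ds-\Gamma(\bxi_r)\Big)\Big]dr .
\]
By Lemma \ref{gamma}, the right side is $O(\delta^{1/12})$ uniformly in $t$. Using \eqref{st1} with $f=0$ and $f'=\h$, we conclude that
\begin{equation}\label{rate}
\big|\E\varphi_a(\h)-\E\varphi_a(T_t^\delta0)\big|\le C\big(\delta^{1/12}+e^{-\kappa t/2}\big).
\end{equation}

The functions $a\mapsto\E\varphi_a(f)$ are smooth and convex, so their gradients converge too. The derivative in $a_0$ is
\[
\P\big(f(x_i)-f(0)+\mathfrak g_i-\mathfrak g_0\le a_0-a_i\ \text{ for all }i\ge1\big).
\]
The characteristic function of $(\mathfrak g_i-\mathfrak g_0)_{i\ge1}$ is a product of Gamma functions and has no zeros. Hence the vector $(T_t^\delta0\,(x_i)-T^\delta_t0\,(0))_i$ converges in law to $(\h(x_i))_i$.

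The law of $T^\delta_t0$ depends only on $(\chi,\kappa,G)$, and not on the subsequence used to define $\h$. So $\h^\eps$ has a unique limit point, and Theorem \ref{t2} is proved. \qed

\subsection{Non-Gaussianity}
We prove Theorem \ref{t3}. Its first assertion has been shown above. If $G=2\kappa\chi$, both steps of $T^\delta$ preserve the law of the increments of $\sqrt\chi B$. Then \eqref{st1} shows that this law is the limit.

Conversely, suppose that $\h$ is Gaussian on $[-l,l]$. We must show that $G=2\kappa\chi$. For centered Gaussian measures the entropy in \eqref{ac} equals $\frac12\sum(\lambda_i-1-\log\lambda_i)$, where $\lambda_i$ are the eigenvalues of one covariance relative to the other. Decreasing $l$, we may assume that all $\lambda_i$ are close to one. The density $\varrho$ of the first measure with respect to the second then has third moment $\prod_i\lambda_i^{-1}(3-2\lambda_i)^{-1/2}<\infty$.

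Let $\h_t(x)=\max_y\{\h(y)+\cL_t(y,x)\}$, with maximizer $X_t(x)$. Fix a smooth $\psi$ with support in $(-l/2,l/2)$ and $\int\psi=0$. Put $Z_t=\langle\h_t-\h,\psi\rangle$. We write $O(t^{a-})$ for a bound $O(t^{a-\gamma})$ valid for all $\gamma>0$ as $t\to0$.

\emph{Step 1: $\E\langle\h_t,\psi\rangle^2-\E\langle\h,\psi\rangle^2=o(t)$.} We have $\E\h(x)^2\le C|x|$ on $[-l,l]$. By Gaussianity and stationarity of the increments, for each $\gamma<1/2$ the variable $\sup_y|\h(y)|/(|y|^\gamma+|y|)$ has all moments. With Proposition \ref{known}(b), this gives for every $k$
\[
\|X_t(x)-x\|_k=O(t^{2/3-}),\qquad\|Z_t\|_k=O(t^{1/3-}).
\]
In particular, for $|x|\le l/2$ we may restrict the maximum defining $\h_t(x)$ to $[-l,l]$, with errors smaller than any power of $t$.

The function $g(y)=\E[\langle\h,\psi\rangle\h(y)]$ is smooth, and $\E[X_t(x)-x]=0$ by \eqref{mean}. Gaussian integration by parts and Taylor's formula give
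\begin{equation}\label{cross}
\E[\langle\h,\psi\rangle Z_t]=\int\psi(x)\,\E[g(X_t(x))-g(x)]\,dx+O(t^2)=O(t^{4/3-}).
\end{equation}
All of this also applies to $\sqrt\chi B$ in place of $\h$. In that case $\E\langle\h_t,\psi\rangle^2$ is constant, by Proposition \ref{known}(c), so \eqref{cross} yields $\|Z_t\|_2=O(t^{2/3-})$. Interpolating with the high moments gives $\|Z_t\|_3=O(t^{5/9-})$ for Brownian initial data. H\"older's inequality with the density $\varrho\in L^3$ now shows that $\E Z_t^2=O(t^{10/9-})$ for $\h$. Together with \eqref{cross}, this proves Step 1.

\emph{Step 2.} Let $\Delta_t=\h_t(x)-\h_t(0)$. For profiles supported on $\{0,x\}$, \eqref{id1} is an identity for differences of the functions $(\Delta_t-c)_+$. Integrating in $c$ and using dominated convergence, we get
\[
\E\Delta_t^2-\E\Delta_0^2=-2\int_0^t\E\big[\Delta_s\{W(X_s(x))-W(X_s(0))\}\big]\,ds .
\]
Domination holds because $\mathsf H\in L^2$, while $\Delta_s$ and $X_s$ have all moments. Hence, boundedly for $|x|\le l$,
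\[
\lim_{t\to0}\frac{\E\Delta_t^2-\E\Delta_0^2}t=-2\E[\h(x)W(x)]=2\kappa\,\E\h(x)^2-G|x| ,
\]
where the last equality is \eqref{stein}, extended to $f=z^2$ by truncation.

Set $x=y-y'$ and integrate against $-\frac12\psi(y)\psi(y')$. By Step 1,
\[
2\kappa\,\E\langle\h,\psi\rangle^2=G\,\E\langle B,\psi\rangle^2 .
\]
So $\h$ is a Brownian motion of variance $G/2\kappa$ on $(-l/2,l/2)$. By \eqref{ac}, this forces $G/2\kappa=\chi$. \qed

\section{Discussion}\label{s5}

\subsection*{Universality} By the scaling symmetry of the directed landscape, $\h$ has the law of $\sqrt{\chi\lambda}\,\h_\vartheta(\cdot/\lambda)$, where $\lambda=(\sqrt\chi/\kappa)^{2/3}$. Here the law of $\h_\vartheta$ depends only on $\vartheta=G/2\kappa\chi$. All reactions satisfying (H) thus lead to a single one-parameter family. For the rates of \cite{GJMM}, the limit is non-Gaussian as soon as the contact term is present.

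\subsection*{Comparison with diffusive transport} The number $G-2\kappa\chi$ is also the amplitude of the non-local part of the covariance in \cite{GJMM}. There the linear dynamics relaxes each Fourier mode separately, and the NESS is Gaussian. Here the flips try to impose the variance $G/2\kappa$, while transport imposes $\chi$ at small scales, and the two are reconciled by a nonlinear mechanism. A continuous process with stationary independent increments is Gaussian. So Theorem \ref{t3} shows in particular that the NESS has macroscopic dependence when $G\ne2\kappa\chi$.

\subsection*{Local equilibrium} Corollary \ref{cor} identifies the exact scale at which the product approximation fails. The exponent in the entropy bound of Theorem \ref{t1} is also optimal when $G\ne2\kappa\chi$. Indeed, by Theorems \ref{t2} and \ref{t3} the entropy of a window of length $\eps^{-2/3}$ stays bounded away from zero, and relative entropy with respect to a product measure is superadditive.

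\subsection*{Open questions} We have treated only the stationary law, and not joint laws at several times. We expect, but have not proved, that $\E\h(x)^2/|x|\to G/2\kappa$ as $|x|\to\infty$. Our proof uses the exact variational formula of TASEP, so partially asymmetric jumps require a new argument. On a torus of size $\eps^{-2/3}$, the natural conjecture is that \eqref{lpp} holds with the periodic directed landscape of \cite{ACS}.

\appendix
\section{Lemmas}

\begin{lemma}\label{dec}
Let $(m_x)$ be a bounded stationary martingale difference sequence with $\|m_0\|_{16}\le\sigma$, and let $N\ge1$. There are bounded sequences $\phi$ and $b$, translation-covariant functions of $m$, such that
\[
m_x=\phi_x-\phi_{x-1}+b_x,\qquad|\phi_x|\le C\sigma\sqrt N,\qquad\|b_0\|_2\le C\sigma/\sqrt N .
\]
Likewise, for every $\beta>0$, a two-sided Brownian motion can be written as in \eqref{reg}, with $\phi$ and $b$ covariant functions of its increments.
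\end{lemma}

\begin{proof}
We may take $\sigma=1$ and $N$ a power of two. For dyadic $r$ let $m^r_x=r^{-1}\sum_{i=0}^{r-1}m_{x-i}$. Then $m^r_x-m^{2r}_x=\phi^r_x-\phi^r_{x-1}$, where $\phi^r_x$ is a combination of $2r$ consecutive terms of $m$ with coefficients in $[0,1]$. By Burkholder's inequality, $\|\phi_0^r\|_{16}\le C\sqrt r$ and $\|m_0^r\|_4\le C/\sqrt r$.

Let $\hat\phi^r$ be $\phi^r$ truncated at the levels $\pm(rN)^{1/4}$, and put $\phi=\sum_{r<N}\hat\phi^r$. Then $|\phi|\le C\sqrt N$. The increment of $\phi^r-\hat\phi^r$ at $x$ is bounded by $|m^r_x-m^{2r}_x|$. It vanishes unless the truncation is active at $x$ or $x-1$, an event of probability at most $C(r/N)^4$. Its $L^2$ norm is therefore at most $C\sqrt r/N$. Since $b$ is $m^N$ plus the sum of these increments over $r<N$, we get $\|b_0\|_2\le C/\sqrt N$.

For Brownian motion take $N=c\beta^2$, replace sums by Wiener integrals, and let $r$ run over $2^{-j}N$ for $j\ge1$. The same series converge.
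\end{proof}

\begin{lemma}\label{shape}
For $\gamma\in(0,\frac12]$ and $t\ge1$,
\[
\E\max_y\Big\{k_t(y,0)+(1-\gamma)\frac{y^2}{4t}\Big\}\le C_\gamma t^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $h^p$ be the height of TASEP started from $\nu_p$, $p\in[0,1]$, with the same clocks and the same centering by $\rho$. Then
\[
k_t(y,0)\le Y_p(y):=h^p_t(q)+\chi t-h^p(y),\qquad\E Y_p(y)=\frac{(y-y_p)^2-y^2}{4t}+O(1),
\]
where $y_p=2(p-\rho)t$.

Let $Q^p$ be the position at time $t$ of a second class particle started at the origin. By \cite[Section 2]{BS},
\[
\mathrm{Var}\,Y_p(y)=p(1-p)\,\E|Q^p-q+y|,\qquad\E Q^p=(1-2p)t,\qquad\E|Q^\rho-vt|\le Ct^{2/3}.
\]
In TASEP, $Q^p$ is stochastically decreasing in $p$. So there is a coupling with $\E|Q^p-Q^\rho|=|y_p|$, and $\mathrm{Var}\,Y_p(y)\le C(t^{2/3}+|y_p|+|y|)$ uniformly in $p$. As a function of $y$, $Y_p$ is a random walk up to an additive constant, so Doob's inequality controls its maximum over an interval.

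For $|y|\le t^{2/3}$ take $p=\rho$. This range contributes $Ct^{1/3}$.

Next consider a block $r\le\pm y\le(1+\gamma')r$, where $\gamma'=\sqrt{\gamma/2}$ and $r\ge t^{2/3}/2$. Choose $p$ with $y_p=\pm r$. On this block the expression in the lemma is at most $O(1)-\gamma r^2/8t+Z$, where $\E Z^2\le Cr$. Moreover $\E(Z-\gamma r^2/8t)_+\le Ct/\gamma r$. Summing over geometric sequences of $r$ gives $C_\gamma t^{1/3}$.

Since $y_p$ ranges over $[-2\rho t,2(1-\rho)t]$, such blocks cover all $y$ with $|y-q|\le(1+c_\gamma)t$. A path reaches any other site only if a Poisson variable of mean $t$ exceeds $(1+c_\gamma)t$. As $\ell_t\le0$, those sites contribute $O(1)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACH} A. Aggarwal, I. Corwin, M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.
\bibitem{ACS} A. Aggarwal, I. Corwin, D. Schmid. Periodic directed landscape. arXiv:2607.18104.
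\bibitem{BCK} Y. Bakhtin, E. Cator, K. Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{BS} M. Bal\'azs, T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).
\bibitem{CLT} L. Cardoso, C. Landim, K. Tsunoda. Critical stationary fluctuations in reaction--diffusion processes. arXiv:2603.09039.
\bibitem{CG} E. Cator, P. Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.} 34 (2006).
\bibitem{DL} B. Dagallier, C. Landim. Critical dynamical fluctuations in reaction-diffusion processes. Preprint (2025).
\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DFL} A. De Masi, P. A. Ferrari, J. L. Lebowitz. Reaction-diffusion equations for interacting particle systems. \emph{J. Stat. Phys.} 44 (1986).
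\bibitem{GJMM} P. Gon\c calves, M. Jara, R. Marinho, O. Menezes. CLT for NESS of a reaction-diffusion model. arXiv preprint (2022).
\bibitem{Hol} R. Holley. Free energy in a Markovian model of a lattice spin system. \emph{Comm. Math. Phys.} 23 (1971).
\bibitem{JM} M. Jara, O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\bibitem{KP} J. Kim, D. Pollard. Cube root asymptotics. \emph{Ann. Statist.} 18 (1990).
\bibitem{LS} C. Landim, S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.
\bibitem{Lig} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{MQR} K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{PFF} A. Parmeggiani, T. Franosch, E. Frey. Totally asymmetric simple exclusion process with Langmuir kinetics. \emph{Phys. Rev. E} 70 (2004).
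\bibitem{Pop} V. Popkov, A. R\'akos, R. D. Willmann, A. B. Kolomeisky, G. M. Sch\"utz. Localization of shocks in driven diffusive systems without particle number conservation. \emph{Phys. Rev. E} 67 (2003).
\bibitem{Rez} F. Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140 (1991).
\bibitem{Sep} T. Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.} 27 (1999).
\bibitem{Spo} H. Spohn. Long range correlations for stochastic lattice gases in a non-equilibrium steady state. \emph{J. Phys. A} 16 (1983).
\bibitem{XZ} L. Xu, L. Zhao. Hydrodynamics for asymmetric simple exclusion on a finite segment with Glauber-type source. arXiv:2402.11921.
\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}

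\end{document}
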